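\documentclass[a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,times}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\sq{\mathsf{q}}
\def\si{\mathsf{i}}
\def\Hc{H_{\mathrm c}}
\def\Hr{H_{\mathrm r}}
\def\Mc{M_{\mathrm c}}
\def\Mr{M_{\mathrm r}}
\def\im{\mathrm{i}}
\def\He{\mathrm{He}}

\begin{document}

\title{Formal Edgeworth expansions for posteriors that are neither concentrated nor log-concave}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the formal Edgeworth expansion of a posterior remains valid when Laplace's method is unavailable. The setting is generalized linear regression with Gaussian covariates, dimension proportional to the sample size, and a correctly specified product prior, such as a spike-and-slab prior. The posterior then does not concentrate, need not be log-concave, and may undergo phase transitions. At every sampling ratio outside a null set of critical values, we prove that the posterior cumulants of an additive functional have the same orders as those of a sum of independent variables. If the prior has a slab component, the Edgeworth expansion for a linear functional is valid to every order, in total variation. The signal strength is unrestricted. The proof also gives the root-$n$ rate of concentration for the overlap of two posterior draws. An example shows that our rate of normal approximation is exact.
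\end{abstract}

\section{Introduction}

An Edgeworth expansion corrects a normal approximation by means of cumulants. Its terms decrease in the usual way only if the standardized cumulant of order $j$ is $O(n^{-(j-2)/2})$. For a sum of independent variables this follows from additivity. For a posterior distribution it requires cancellations among moments, and more of them at each order. \citet{KK} identified these cancellations as the main obstacle to a valid posterior Edgeworth expansion, and obtained them in regular parametric models by Laplace's method.

Their expansion is centered at the posterior mean and scaled by the posterior standard deviation. Its statement therefore makes no reference to a mode, a Hessian or a consistent estimator, although its proof uses all three. One would like to know whether the expansion is only a consequence of Laplace's method, or whether it also describes posteriors to which that method does not apply.

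Regression with $p$ coefficients and $n\approx\alpha p$ observations is a natural test. Each coefficient retains a posterior variance comparable to its prior variance. Under a spike-and-slab prior the posterior is a mixture over $2^p$ models. The limiting Bayes risk can jump as $\alpha$ varies, and over some ranges of $\alpha$ no efficient algorithm is known to attain it \citep{BKMMZ}.

We show that the expansion is valid in this setting. Let $S=\sum_i\lambda_i\theta_i$ with $\max_i|\lambda_i|=1$, and let $m=\sum_i\lambda_i^2$ be the effective number of coefficients in $S$. We prove that the $j$th standardized posterior cumulant of $S$ is $O_P(m^{-(j-2)/2})$, and that the expansion with $k$ terms has error $O_P(m^{-k/2})$ in total variation. The bounds hold for every $j$ and $k$, uniformly in $\lambda$. When the weights are spread over a positive fraction of the coefficients, $m$ is of order $n$ and these are the classical rates. The only values of $\alpha$ excluded are those at which a scalar variational problem has several solutions or a degenerate one.

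The main results are Theorem~\ref{thm:cum}, on cumulants, and Theorems~\ref{thm:den} and~\ref{thm:cdf}, on the density and distribution function. Section~2 reviews earlier work and Section~3 contains the statements and proofs. Section~4 compares the results with existing expansions, and Section~5 treats spike-and-slab regression.

\section{Background}

\subsection{Posterior Expansions}

In fixed dimension, expansions about the maximum likelihood estimate or the mode were developed by \citet{Johnson}, \citet{TK} and \citet{Weng}, among others. In growing dimension, \citet{Kat} obtained Bernstein--von Mises theorems for $p^2=o(n)$. \citet{KatKat} carried Laplace expansions up to the concentration threshold, with error $O(p^{L+1}/n^L)$ at order $L$. These results rest on the behavior of the posterior near a dominant mode.

\subsection{Posteriors That Do Not Concentrate}

For $p$ proportional to $n$ and a correctly specified prior, \citet{RP} and \citet{BKMMZ} determined the limiting mutual information and Bayes risk. \citet{SS} showed, for strongly log-concave priors and canonical links, that finite-dimensional posterior marginals converge to Gaussian tilts of the prior. \citet{LDM} proved central limit theorems for linear functionals under general product priors, in a regime of low signal-to-noise ratio. We know of no earlier bounds on cumulants of all orders, or valid Edgeworth expansions, for general product priors at arbitrary signal strength.

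\subsection{Cavity Expansions and Posterior Cumulants}

Our basic tool is the cavity method of \citet{Tal}, which removes one coordinate or one observation by Gaussian interpolation. For the Sherrington--Kirkpatrick model at high temperature, \citet{BMRT} expanded overlap moments to higher order, and \citet{ABSY} bounded higher truncated correlations. The closest work outside high temperature is that of \citet{EKJ}. They bounded four moments of the overlap at the optimal rate in the spiked Wigner model, away from its transitions; see also \citet{CCM}. We follow their plan of localizing the overlap first and then applying the cavity method.

Their localization uses an interpolation bound specific to that model. Ours instead combines a blowing-up argument, in the spirit of \citet{AGK}, with selection on held-out data. The decomposition of the linearized cavity equations goes back to \citet{AT}, and solving such equations recursively is familiar from random matrix theory \citep{BG}. To obtain the cancellations in the cumulants, we run the recursion for several exponential tilts of the posterior at once. The tilts are formal power series, so every estimate is made under the correctly specified model.

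\section{Main results}

Let $\theta_1,\dots,\theta_p$ be independent with law $\pi$, and put $\rho=E\theta_1^2$. Let $n=\lfloor\alpha p\rfloor$, and let $x_1,\dots,x_n$ be independent $N(0,I_p/p)$ vectors, independent of $\theta$. Given these, the responses $y_\mu$ are independent with densities $f(\cdot\,|\,u_\mu)$, where $u_\mu=x_\mu^\top\theta$. Probabilities refer to this joint law, and $\langle\cdot\rangle$ denotes posterior expectation. Write $\ell=\log f$ and $s=\partial_u\ell$. We assume the following throughout.
\begin{enumerate}
\item The prior $\pi$ is sub-Gaussian and is not a point mass.
\item Either $y$ takes finitely many values and $f>0$, or $y-u$ is an independent error which is the sum of a nondegenerate normal variable and an independent variable with all moments finite. For each $k\ge2$, the derivative $\partial_u^k\ell$ exists and is bounded.
\item When $u\sim N(0,\rho)$, the conditional mean $E(u\,|\,y)$ is not almost surely zero.
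\end{enumerate}
Normal linear, logistic and probit regression satisfy Assumptions 2 and 3. Neither $\pi$ nor $f$ need be log-concave. Assumption 3 excludes models that cannot distinguish $\theta$ from $-\theta$.

A \emph{replica} is a draw from the posterior. Replicas carry superscripts and are independent given the data. We write $(v,v')=v^\top v'/p$ and $\|v\|^2=(v,v)$, and call $R_{ab}=(\theta^a,\theta^b)$ the \emph{overlap}.

Two scalar models describe the limit. In the first, $\theta\sim\pi$ and we observe $r^{1/2}\theta$ plus standard normal noise. In the second, $u=\xi+w$ with independent $\xi\sim N(0,q)$ and $w\sim N(0,\rho-q)$, and we observe $\xi$ and $y\sim f(\cdot\,|\,u)$. Let $E_*$ denote expectation over the data and replicas of either model, and put
\[
\sq(r)=E_*(\theta^1\theta^2),\qquad \si(q)=E_*(s^1s^2).
\]
Jensen's inequality and Gaussian integration by parts give $\si(q)\ge\si(0)=E\{E(u\,|\,y)^2\}/\rho^2>0$. Let $\mathcal D$ be the set of $\alpha>0$ for which
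\begin{equation}\label{pot}
q\mapsto\inf_{r\ge0}\Big\{\int_0^r\sq+\alpha\int_0^q\si-rq\Big\}
\end{equation}
has a unique maximizer $q(\alpha)$ in $[0,\rho]$. We use one result from \citet[Theorem 2 and supplement]{BKMMZ}, whose potential is half the expression in braces, up to an additive constant. The complement of $\mathcal D$ is countable, $q(\alpha)$ is continuous on $\mathcal D$, and
\begin{equation}\label{known}
|R_{12}|\to q(\alpha)\quad\text{in probability, for }\alpha\in\mathcal D .
\end{equation}
We call $\alpha$ \emph{regular} if $\alpha\in\mathcal D$ and, at $q=q(\alpha)$ and $r=\alpha\si(q)$,
\[
\Lambda=\alpha\,\sq'(r)\,\si'(q)\ne1 .
\]
Lemma~\ref{lem:loc} shows that almost every $\alpha$ is regular.

The functional of interest is
\[
S=\sum_{i=1}^p\lambda_iT(\theta_i),\qquad \max_i|\lambda_i|=1,\qquad m=\sum_i\lambda_i^2,
\]
where $\lambda$ is deterministic and $T$ is measurable and of polynomial growth. Without loss of generality $ET(\theta_1)=0$. The posterior cumulants of $S$ are denoted by $\beta_j$.

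Constants $c,C>0$ may depend on $\pi,f,\alpha,T$ and on fixed orders of moments and expansions, but not on $p$ or $\lambda$. We write $Y=O_L(x)$ if every moment of $|Y|/x$ is bounded. An event holds \emph{with overwhelming probability} if its complement has probability $O(p^{-K})$ for every $K$.

The true parameter $\theta^0$ is exchangeable with the replicas given the data. Hence $S^a=O_L(m^{1/2})$ and $R_{aa}-\rho=O_L(p^{-1/2})$. Under Assumption 2, $f$ is bounded and the conditional moments of $\ell(y\,|\,u)$ are bounded in $u$. Integrating the inequality $f(y\,|\,u+x)\ge f(y\,|\,u)\exp(xs-Cx^2)$ gives
\begin{equation}\label{subg}
E(e^{xs}\,|\,u)\le e^{Cx^2}.
\end{equation}
A \emph{column function} $\psi(\theta_i)$ is a function of polynomial growth of finitely many $\theta_i^a$. A \emph{row function} $g_\mu$ is a function of $y_\mu$ and finitely many $u_\mu^a$, smooth in the latter, such that it and each of its derivatives are bounded by a polynomial in the $|s_\mu^a|$. Both kinds are $O_L(1)$, by H\"older's inequality. The operator $D_cg=\partial g/\partial u^c+s^cg$ preserves the class of row functions. Put
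\[
Q_{cd}=\frac1p\sum_\mu(D_cD_d1)_\mu .
\]
The summands of $Q_{cc}$ have the law of conditionally independent centered variables, so $Q_{cc}=O_L(p^{-1/2})$.

\subsection{Interpolation and Localization}

Give each replica label a \emph{type} in $\{0,\dots,L\}$, with infinitely many labels of each type. A replica of type $l$ is drawn from the posterior tilted by $e^{h_lS}$, where $h_0=0$. Write $\nu(F)=E\langle F\rangle$. We regard $\nu(F)$ as a formal power series in $h=(h_1,\dots,h_L)$, truncated at a fixed degree $J$, and a bound on a series means a bound on each coefficient. A coefficient is a linear combination of untilted expectations of $F$ times at most $J$ factors $S^a$. Thus
\begin{equation}\label{coef}
F=O_L(x)\quad\text{implies}\quad\nu(F)=O(m^{J/2}x).
\end{equation}
Probabilities and the symbol $O_L$ always refer to $h=0$.

Suppose that, outside a finite set $A$ of labels, the number $z_c$ depends only on the type of $c$. Let $A_l$ be the set of labels of type $l$ in $A$, choose $c_l\notin A$ of type $l$, and define
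\begin{equation}\label{rsum}
\sum_cz_c=\sum_{c\in A}z_c+\sum_ln_lz_{c_l},\qquad n_l=1\{l=0\}-|A_l| .
\end{equation}
This does not change when $A$ is enlarged, and $\sum_c1=1$. Double sums are defined by iteration, in either order. All unrestricted sums over labels have this meaning.

In this subsection we allow any sample size $N\in[\alpha p/2,2\alpha p]$ and any $q\in[0,\rho]$ and bounded $r\ge0$. Put
\[
\bar R_{cd}=R_{cd}-q\quad(c\ne d),\qquad\bar R_{cc}=R_{cc}-\rho,\qquad\bar Q_{cd}=Q_{cd}-r1\{c\ne d\}.
\]
The \emph{row interpolation} replaces one predictor $u_\mu$ by $t^{1/2}u_\mu+(1-t)^{1/2}(\xi+w)$, with $\xi$ observed and $w$ unknown. The \emph{column interpolation} multiplies column $i$ of the design by $t^{1/2}$, and adds an observation $z$ of $\{r(1-t)\}^{1/2}\theta_i$ in standard normal noise. For $t\in[0,1]$ each is a correctly specified Bayesian model, with expectation $\nu_t$ and probability $P_t$. At $t=1$ we have the original model. At $t=0$ the chosen row or coordinate is an independent copy of a scalar model.

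\begin{lemma}\label{lem:int}
In the row interpolation, if $F$ does not involve row $\mu$, then
\begin{equation}\label{drow}
\frac{d}{dt}\nu_t(g_\mu F)=\frac12\sum_{c,d}\nu_t\{\bar R_{cd}\,(D_cD_dg)_\mu F\}.
\end{equation}
In the column interpolation, with $\partial_{\mu c}=\partial/\partial u_\mu^c$,
\begin{equation}\label{dcol}
\frac{d}{dt}\nu_t(F)=\frac12\sum_{c,d}\nu_t\Big[\theta_i^c\theta_i^d\Big\{\bar Q_{cd}F+\frac1p\sum_\mu(2s_\mu^c\partial_{\mu d}F+\partial_{\mu c}\partial_{\mu d}F)\Big\}\Big].
\end{equation}
Here $F$ is a polynomial in row functions, whose coefficients are functions of the replicas of polynomial growth. In both interpolations, an event $\mathcal E$ involving the data and a fixed number of replicas satisfies
\begin{equation}\label{transfer}
P_t(\mathcal E)\le CP_1(\mathcal E)^c+Ce^{-cp}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ involve the labels in $A$, and let $Z_l$ be the normalizing constant for type $l$. The marginal density of the responses is $Z_0$. So $\nu_t(F)$ is obtained by integrating $F$ against the unnormalized posteriors, multiplying by $\prod_lZ_l^{n_l}$, and integrating over $y$ and the Gaussian variables. For $z$ we use the standard normal law as reference measure.

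Gaussian integration by parts expresses the $t$-derivative through second derivatives in the predictors, weighted by the derivatives of their covariances. These weights are $\bar R_{cd}$ for the row interpolation and $\theta_i^c\theta_i^d/p$ for the column interpolation. The likelihood of $z$ contributes $-\frac r2\sum_{c\ne d}\theta_i^c\theta_i^d$. Differentiating $Z_l^{n_l}$ introduces a new replica with the coefficient in \eqref{rsum}. All the integrands have finite moments, and \eqref{drow} and \eqref{dcol} follow.

Let $\mathcal L=dP_t/dP_1$ for the parameter and data together, and let $\bar{\mathcal L}$ be the corresponding ratio for the data alone. Let $\Delta_\mu$ be the change in the predictor. By \eqref{subg}, for $0<\varkappa\le1$ the $P_t$-expectation of $\mathcal L^\varkappa$, given everything but $y$ and $z$, is at most $\exp\{C\varkappa(\sum_\mu\Delta_\mu^2+\theta_i^2)\}$. The term $\theta_i^2$ is absent in the row case. Outside an event of probability $Ce^{-cp}$, both $\|\theta\|^2$ and $\sum_\mu x_{\mu i}^2$ are bounded. Taking $\varkappa$ small gives $P_t(\mathcal L>B)\le CB^{-\varkappa}+Ce^{-cp}$. Also $P_t(\bar{\mathcal L}<1/B)\le1/B$. For $k$ replicas the density ratio is $\bar{\mathcal L}^{1-k}\prod_a\mathcal L^a$. Hence
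\[
P_t(\mathcal E)\le B^{2k-1}P_1(\mathcal E)+CB^{-\varkappa}+Ce^{-cp},
\]
and optimizing over $B\ge1$ proves \eqref{transfer}.
\end{proof}

In the column interpolation, the values of $Q_{cd}$ computed from the predictors at $t$ and at $1$ differ by $O_L(p^{-1/2})$. So \eqref{transfer} transfers polynomial bounds on $\bar Q$, as well as on $\bar R$. The calculation in the proof, applied to the scalar models, gives
\begin{equation}\label{dscalar}
\sq'(r)=\frac12\sum_{c\ne d}E_*(\theta^1\theta^2\theta^c\theta^d),\qquad
\si'(q)=\frac12\sum_{c\ne d}E_*\{D_cD_d(s^1s^2)\}.
\end{equation}
Repeating it shows that both functions are smooth up to the ends of their domains.

The limit \eqref{known} comes with no rate and no tail bound. The next lemma is the means of obtaining both. Let $M(N)=\rho-ER_{12}$ be the Bayes risk, under the loss $\|\cdot\|^2$, with $N$ observations. It is nonincreasing in $N$. Put $\delta=p^{-1/100}$ and $n'=\lceil\delta p\rceil$. A \emph{combination} is a vector $v=\sum_{a=1}^kc_a\theta^a$ with deterministic coefficients, $k\le3/\delta$ and $\sum|c_a|\le2$.

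\begin{lemma}\label{lem:boost}
Fix $B$. Suppose that a combination based on $N$ observations satisfies $P(\|\theta^0-v\|^2\le x)\ge p^{-B}$. Then some randomized estimator $\hat\theta$ based on $N+n'$ observations satisfies $\|\theta^0-\hat\theta\|^2\le x+\delta$ with overwhelming probability. Moreover $M(N+n')\le x+2\delta$ for large $p$. Both conclusions are uniform in $v$, $x$ and $N$.
\end{lemma}

\begin{proof}
The set $\Theta=\{\|\theta\|^2\le\rho+1,\ \max|\theta_i|\le\log p\}$ has overwhelming prior probability. For $\mathcal K\subset\Theta^k$ of positive prior measure, let $G_{\mathcal K}$ be the log probability of $\mathcal K$ under $k$ draws from the posterior conditioned on $\Theta$.

Fix $\theta^0\in\Theta$. Adding one observation $(x_\mu,y_\mu)$ changes $G_{\mathcal K}$ by the logarithm of an average of $\prod_af(y_\mu\,|\,x_\mu^\top\theta^a)$, minus $k$ times the logarithm of an average of $f(y_\mu\,|\,x_\mu^\top\theta)$. The averaging measures are supported in $\Theta^k$ and $\Theta$, and do not involve that observation. Bound these logarithms above using $f\le C$, and below using Jensen's inequality and the bound on $\partial_u^2\ell$. The change is $O_L(k)$, whatever the other observations are. Burkholder's inequality gives
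\begin{equation}\label{conc}
G_{\mathcal K}-E_{\theta^0}G_{\mathcal K}=O_L(kp^{1/2}).
\end{equation}
The laws of one observation under $\theta,\theta'\in\Theta$ are within Hellinger distance $C\|\theta-\theta'\|$, because the Fisher information of $f$ is bounded. Exchanging the observations one at a time gives
\begin{equation}\label{lip}
|E_\theta G_{\mathcal K}-E_{\theta'}G_{\mathcal K}|\le Ckp\|\theta-\theta'\|.
\end{equation}

Let $\mathcal K(\theta)\subset\Theta^k$ be the set where $\|\theta-v\|^2\le x$. By hypothesis, with probability at least $cp^{-B}$ we have $\theta^0\in\Theta$ and $G_{\mathcal K(\theta^0)}\ge-C\log p$. By \eqref{conc}, the set of $\theta\in\Theta$ with $E_\theta G_{\mathcal K(\theta)}\ge-p^{2/3}$ then has prior probability at least $cp^{-B}$. Apply the bounded differences inequality to the Hamming distance from this set. With overwhelming probability, $\theta^0$ differs from one of its members $\theta$ in at most $p^{2/3}$ coordinates, so that $\|\theta^0-\theta\|\le2p^{-1/6}\log p$. Now \eqref{conc} and \eqref{lip} give $G_{\mathcal K(\theta)}\ge-p^{0.85}$ with overwhelming probability.

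Draw $\lceil\exp(p^{0.9})\rceil$ independent copies of $v$ using the conditioned posterior. With overwhelming probability one of them has $\|\theta^0-v\|^2\le x+o(\delta)$. It remains to select a good copy. Let $\chi(y)$ be the sign of $E(u\,|\,y)$, and let $b(\varsigma)=E\{\chi(y)u\}/\varsigma$ for $u\sim N(0,\varsigma)$. This function is smooth, and $b(\rho)>0$ by Assumption 3. For a new observation, $\chi(y_\mu)x_\mu^\top v$ is sub-Gaussian with mean $b(\|\theta^0\|^2)(\theta^0,v)$. Its average over the $n'$ new observations is within $c\delta$ of this mean, except with probability $2\exp(-c'p^{0.97})$. Dividing by $b(\rho)$ therefore estimates $(\theta^0,v)$ to within $\delta/5$, simultaneously for all copies, with overwhelming probability. Let $\hat\theta$ be the copy that minimizes the resulting estimate of $\|v\|^2-2(\theta^0,v)$. The bound on the risk follows because $\|\hat\theta\|\le C$.
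\end{proof}

\begin{lemma}\label{lem:loc}
For $\alpha\in\mathcal D$, the values $q=q(\alpha)$ and $r=\alpha\si(q)$ satisfy $q=\sq(r)$ and $0<q<\rho$. Almost every $\alpha>0$ is regular. If $\alpha$ is regular, then $R_{12}-q=O_L(p^{-\gamma})$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
Put $\Delta=\Delta(N)=M(N-n')-M(N+n')+\delta$ and $M=M(N)$. We first show that, if $\Delta\le1$, then with $N$ observations
\begin{equation}\label{window}
|R_{12}-\rho+M|\le C\Delta^{1/4}\quad\text{with overwhelming probability.}
\end{equation}
Let $k=\lceil1/\delta\rceil$. The mean of $k$ replicas based on $N-n'$ observations has risk $(1+1/k)M(N-n')$. By Markov's inequality its loss is at most $M+C\Delta$ with probability at least $c\delta$. Lemma~\ref{lem:boost} and exchangeability give the first bound below, for an estimator $\hat\theta$ based on $N$ observations. The contrapositive of that lemma gives the second, for any combination $v$ based on $N$ observations:
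\begin{equation}\label{two}
\|\theta^a-\hat\theta\|^2\le M+C\Delta\quad(0\le a\le k),\qquad\|\theta^0-v\|^2\ge M-3\Delta .
\end{equation}
Both hold with overwhelming probability.

Let $\bar\theta$ be the mean of $\theta^0,\dots,\theta^k$. Comparing each replica with the mean of the others shows that $\|\theta^a-\bar\theta\|^2\ge M-C\Delta$. The average over $a$ of $\|\theta^a-\hat\theta\|^2-\|\theta^a-\bar\theta\|^2$ is $\|\bar\theta-\hat\theta\|^2$, which is thus at most $C\Delta$. So the mean $v$ of $\theta^1,\dots,\theta^k$ has $\|\theta^0-v\|^2\le M+C\Delta^{1/2}$. Applying \eqref{two} to $v\pm\Delta^{1/4}v'$ gives $|(\theta^0-v,v')|\le C\Delta^{1/4}$ for $v'=v$ and for $v'=\theta^{k+1}$. By exchangeability the same bound holds for $(\theta^{k+1}-v,v)$. Up to $C\Delta^{1/4}$, we conclude that $(\theta^0,\theta^{k+1})=\|v\|^2=\rho-M$. This is \eqref{window}.

Next, $M(N)\to\rho-q$ whenever $N/p\to\alpha\in\mathcal D$. The lower bound follows from monotonicity and \eqref{known} at points of $\mathcal D$ just above $\alpha$. For the upper bound take $\alpha'<\alpha$ in $\mathcal D$ and a fixed $k$. With $\lfloor\alpha'p\rfloor$ observations, the random coefficients $c_a=\operatorname{sign}(R_{0a})/k$ give loss at most $\rho-q(\alpha')+2\rho/k$, with probability tending to one. One of the $2^k$ deterministic sign patterns therefore achieves this loss with probability bounded below. Apply Lemma~\ref{lem:boost}, and let $k\to\infty$ and $\alpha'\uparrow\alpha$.

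Among $\lceil\delta^{-1/2}\rceil$ adjacent intervals of length $2n'$, there is one on which $M$ decreases by at most $\rho\delta^{1/2}$. So there are $N_-\le n-n'$ and $N_+\ge n+n'$ with $|N_\pm-n|\le C\delta^{1/2}p$ and $\Delta(N_\pm)\le C\delta^{1/2}$. Take $N=N_\pm$, and interpolate with $\tilde q=\rho-M(N)$ and $\tilde r=\alpha\si(\tilde q)$. By \eqref{window} and \eqref{transfer}, $\nu_t(\bar R_{cd}^2)\le Cp^{-c}$.

Let $g=s^1s^2-\si(\tilde q)$. By symmetry, the second moment of $N^{-1}\sum_\mu g_\mu$ is $\nu(g_1N^{-1}\sum_{\mu>1}g_\mu)+O(1/p)$. The last expectation vanishes at $t=0$, so \eqref{drow} bounds it by $Cp^{-c}$. Hence $\nu(\bar Q_{cd}^2)\le Cp^{-c}$. Applying \eqref{transfer}, and then \eqref{dcol} with $F=\theta_1^1\theta_1^2$, gives
\[
|\tilde q-\sq\{\alpha\si(\tilde q)\}|\le Cp^{-c}.
\]
Since $\tilde q\to q$, we obtain $q=\sq(r)$. Since $0<r<\infty$, we have $0<q<\rho$.

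If $\Lambda\ne1$, the last display gives $|\tilde q-q|\le Cp^{-c}$ at both $N_-$ and $N_+$. By monotonicity, $\Delta(n)$ and $|M(n)-\rho+q|$ are $O(p^{-c})$, and \eqref{window} gives the stated bound on $R_{12}$. Finally, $\alpha=r/\si\{\sq(r)\}$, and this smooth function of $r$ has derivative $(1-\Lambda)/\si(q)$. By Sard's theorem, the values of $\alpha$ with $\Lambda=1$ form a null set.
\end{proof}

\subsection{The Cavity Equations}

From now on $\alpha$ is regular, $N=n$, and $q,r$ are as in Lemma~\ref{lem:loc}. Call a vector $\omega$ \emph{admissible} if $|\omega_i|\le1$ and $\sum\omega_i^2\le m$. Examples are $\lambda$, the constant vector with entries $\epsilon=(m/p)^{1/2}$, and coordinatewise products of admissible vectors. A \emph{column fluctuation} and a \emph{row fluctuation} are, respectively,
\[
\Phi=\frac1m\sum_i\omega_i\psi(\theta_i)\qquad\text{and}\qquad\Phi=\frac\epsilon m\sum_\mu g_\mu,
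\]
where $\omega$ is admissible and $E_*\psi=E_*g=0$. Let $\psi_{cd}$ and $g_{cd}$ be the $E_*$-centered versions of $\theta^c\theta^d$ and $D_cD_d1$. Let $\tilde R_{cd}$ and $\tilde Q_{cd}$ be their fluctuations, with $\omega_i=\epsilon$. Then
\[
\bar R_{cd}=\epsilon\tilde R_{cd},\qquad\bar Q_{cd}=\epsilon\{\tilde Q_{cd}+O(1/m)\},
\]
where the $O(1/m)$ is deterministic.

Let the labels $1$ and $2$ have type $0$. For real $|\tau|\le m^{-1/4}$ put $W=\exp\{\im\tau(S^1-S^2)\}$ and $[F]=\nu(FW)$. A \emph{term of order} $k+2j+3l$ is the product of a bounded constant, $k$ fluctuations, a monomial of degree $j$ in $(h,\tau)$, and $m^{-l}$. In each finite sum of terms below, the number of terms and the functions $\psi,g$ that occur do not depend on $p$ or $\lambda$.

\begin{lemma}\label{lem:cav}
Let $F$ be a product of $k\ge0$ fluctuations, and fix $K$. For a row fluctuation and a column fluctuation $\Phi$, respectively,
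\begin{align}
[\Phi F]&=\frac\alpha2\sum_{c,d}E_*(D_cD_dg)\,[\tilde R_{cd}F]+[\mathcal T]+\text{error},\label{row}\\
[\Phi F]&=\frac{\epsilon\sum_i\omega_i}{2m}\sum_{c,d}E_*(\psi\,\theta^c\theta^d)\,[\tilde Q_{cd}F]+[\mathcal T]+\text{error},\label{col}
\end{align}
where $\mathcal T$ is a finite sum of terms of order at least $k+2$. The error is $O(p^{-K})$, plus finitely many expectations of a term multiplied by a variable that is $O_L(|\tau|^K)$.

When $h=\tau=0$, each term of $\mathcal T$ is obtained from $F$ by deleting $j\ge0$ factors, multiplying by $O(m^{-l})$ with $l\ge j$, and appending new fluctuations. If $l=0$, at least two are appended, including an $\tilde R$ in \eqref{row} and a $\tilde Q$ in \eqref{col}. The column fluctuations appended in \eqref{col} are $O_L(1)$.
\end{lemma}

We record a consequence first. Take $h=\tau=0$ and $F=\Psi^{L-1}$, where $\Psi$ is a fluctuation and $L$ is even, and put $Y=\nu(\Psi^L)^{1/L}$. Suppose that the appended fluctuations are $O_L(1)$, and that their product is $O_L(x)$ when $l=0$. By H\"older's inequality, $[\mathcal T]$ and the error are at most a constant times
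\begin{equation}\label{holder}
\mathcal B(x)=(x+m^{-1/2})Y^{L-1}+\sum_{j=1}^{L-1}m^{-j}Y^{L-1-j}.
\end{equation}
An inequality $Y^L\le C\mathcal B(x)$ implies $Y\le C(x+m^{-1/2})$.

\begin{proof}[Proof of Lemma~\ref{lem:cav}]
Let $F^{(\mu)}$ be $F$ with summand $\mu$ omitted from each row factor. In the row interpolation, $\nu_0(g_\mu F^{(\mu)}W)=0$. Expand this in a Taylor series about $t=1$. By \eqref{drow}, each differentiation changes the row function and supplies a factor $\bar R=\epsilon\tilde R$. By Lemma~\ref{lem:loc} and \eqref{transfer}, $\bar R=O_L(p^{-\gamma/2})$ under every $\nu_t$. Since $F^{(\mu)}=O_L(p^k)$, a long enough expansion has remainder $O(p^{-K-1})$.

At $t=1$, write each factor of $F^{(\mu)}$ as the complete fluctuation minus its omitted summand. Choosing the summand deletes a factor and supplies $\epsilon/m$, which raises the order by two. Multiply by $\epsilon/m$ and sum over $\mu$. Apart from $\Phi F$, every resulting expression contains a sum
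\[
\frac{\epsilon^j}m\sum_\mu g'_\mu=\epsilon^{j-2}\frac np\,E_*g'+\epsilon^{j-1}\Phi',\qquad j\ge2,
\]
where $\Phi'$ is a row fluctuation. The only contribution of order $k+1$ comes from one differentiation and the constant in this display. As $n/p=\alpha+O(1/p)$, this proves \eqref{row}.

When $m=p$, all fluctuations are $O_L(1)$. So \eqref{row} and \eqref{holder}, with $\Psi=\Phi$, show that $\bar Q=O_L(p^{-\gamma})$; we may assume $\gamma\le1/2$. By \eqref{transfer}, $\bar Q=O_L(p^{-\gamma/2})$ throughout the column interpolation.

Let $F^{(i)}$ and $W^{(i)}$ omit summand $i$ from each column factor and from $S^1-S^2$. Let $\bar\psi(\lambda_ih)$ be the expectation of $\psi$ in the tilted scalar model. It is a series without constant term. In the column interpolation,
\[
\nu_0\big(\{\psi(\theta_i)-\bar\psi(\lambda_ih)\}F^{(i)}W^{(i)}\big)=0 .
\]
Again expand about $t=1$. By \eqref{dcol}, a differentiation multiplies by $\theta_i^c\theta_i^d$ and does one of two things. Either it supplies $\bar Q_{cd}$, or it replaces $j\in\{1,2\}$ row fluctuations by $(\epsilon/m)^j\{O(1)+\epsilon\Phi'\}$, with $\Phi'$ a row fluctuation. In both cases it supplies a factor $\epsilon$ and raises the order. The increase is exactly one only for $\epsilon\tilde Q_{cd}$.

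To bound the Taylor remainder, write each row fluctuation as $\epsilon^{-1}$ times an average that is $O_L(1)$. The first operation gains $p^{-\gamma/2}$. The second gains $p^{-j}$ and removes at most $j$ factors $\bar Q$. So each differentiation gains at least $p^{-\gamma/2}$, and a long enough expansion has remainder $O(p^{-K-1})$.

At $t=1$, restore the omitted summands of $F^{(i)}$. Each use of one raises the order by two and supplies an admissible weight. Expand $\bar\psi$ in $h$, and expand $W^{(i)}/W$ in $\tau$ with a remainder of degree $K$. Each power raises the order by two and supplies the weight $\lambda_i$. Multiply by $\omega_i/m$ and sum over $i$. Apart from $\Phi F$, every expression contains a sum $m^{-1}\sum_i\omega_i\omega_i'\psi'(\theta_i)$ with $\omega'$ admissible. Since $\sum|\omega_i\omega'_i|\le m$, this sum is a bounded constant plus a column fluctuation that is $O_L(1)$. For the remainder in $\tau$, the same sum is $O_L(|\tau|^K)$. Collecting the contribution of order $k+1$ gives \eqref{col}.
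\end{proof}

We now study the linear part of these equations. For a finite set $A$ of labels, let $V$ be the space of symmetric arrays $(v_{cd})$ that are invariant under the type-preserving permutations fixing each label in $A$. It has finite dimension. Define operators on $V$ by
\[
(\Hc v)_{ab}=\frac12\sum_{c,d}E_*(\psi_{ab}\theta^c\theta^d)v_{cd},\qquad
(\Hr v)_{ab}=\frac\alpha2\sum_{c,d}E_*(D_cD_dg_{ab})v_{cd}.
\]
Put $\varrho_a=\sum_{d\ne a}v_{ad}$, and let $\mathcal Pv$ be the function $a\mapsto(\varrho_a,v_{aa})^\top$, taken modulo constant functions.

\begin{lemma}\label{lem:lin}
(a) There are $2\times2$ matrices $\Mc,\Mr$, not depending on $A$ or the number of types, such that $\mathcal P\Hc=\Mc\mathcal P$ and $\mathcal P\Hr=\Mr\mathcal P$.

(b) If $v=\Hc\Hr v$ and $\mathcal Pv=0$, then $v=0$.

(c) There is a bounded row function $g$ of one replica, with $E_*g=0$, having the following property. Put $(H_0v)_a=\frac12\sum_{c,d}E_*(D_cD_dg^a)v_{cd}$. If $v$ has zero diagonal and $H_0v=0$, then $\mathcal Pv=0$.
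\end{lemma}

\begin{proof}
The coefficients of either operator $H$ depend only on the coincidences among $a,b,c,d$. Hence there are constants such that, for $a\ne b$,
\begin{align*}
(Hv)_{ab}&=\eta v_{ab}+\eta_1(\varrho_a+\varrho_b)+\eta_2(v_{aa}+v_{bb})+\eta_3\textstyle\sum_c\varrho_c+\eta_4\sum_cv_{cc},\\
(Hv)_{aa}&=\eta_5\varrho_a+\eta_6v_{aa}+\eta_7\textstyle\sum_c\varrho_c+\eta_8\sum_cv_{cc}.
\end{align*}
Since $\sum_{b\ne a}1=0$, the sum of the first line over $b\ne a$ is $(\eta-\eta_1)\varrho_a-\eta_2v_{aa}$ plus a constant. This proves (a).

Let $\mathbf e$ have ones off the diagonal and zeros on it. Its $\varrho_a$ vanish, so $H\mathbf e=\eta\mathbf e$. By \eqref{dscalar}, $\eta=\sq'(r)$ for $\Hc$ and $\eta=\alpha\si'(q)$ for $\Hr$. The off-diagonal entries of $\Hc\Hr v-\Lambda v$ therefore have the form $z_a+z_b$. If $v=\Hc\Hr v$, then so do those of $v$, because $\Lambda\ne1$. In that case $\varrho_a=\sum_cz_c-z_a$. If also $\mathcal Pv=0$, then $v$ is a linear combination of $\mathbf e$ and the identity array. The diagonal entries of $\Hr v$ are then multiples of $E_*(\partial_u^4f/f)=0$. So $\Hr v$, and hence $v$, is a multiple of $\mathbf e$. Now $v=\Lambda v$, which proves (b).

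For (c), let $Z(y,\xi)$ be the density of $y$ given $\xi$ in the scalar model, and let $\hat g=E(g\,|\,y,\xi)$. Primes denote derivatives in $\xi$, and $\phi_q$ is the $N(0,q)$ density. The conditional means of $s$ and $Dg$ are $Z'/Z$ and $(Z\hat g)'/Z$. For $v$ with zero diagonal, $(H_0v)_a$ is thus a constant plus $\eta_0\varrho_a$, where
\[
\eta_0=E_*\{(D_1g^1)s^2\}-E_*(g^1s^2s^3)=\iint\phi_qZ'\hat g'\,d\xi\,dy .
\]
Centering $g$ does not change $\eta_0$, and it suffices to make $\eta_0\ne0$.

Suppose that $\eta_0=0$ for all $g=1\{y\in B\}\chi(u)$ with $\chi$ smooth and compactly supported. Integration by parts shows that, for almost every $y$, the convolution of $(\phi_qZ')'/Z$ with $\phi_{\rho-q}$ vanishes. The former function is integrable. Indeed, Jensen's inequality gives $E(w^2\,|\,y,\xi)\le C\{1+\log(C/Z)\}\le C_y(1+\xi^2)$, so $Z'/Z$ and $Z''/Z$ grow at most polynomially. Taking Fourier transforms gives $(\phi_qZ')'=0$, that is, $Z'=c(y)\exp(\xi^2/2q)$. As $Z$ is bounded, $c(y)=0$. Then $\si(q)=0$, a contradiction.
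\end{proof}

\begin{lemma}\label{lem:mom}
Every fluctuation is $O_L(m^{-1/2})$.
\end{lemma}

\begin{proof}
Take $h=\tau=0$, and first let $m=p$, so that $\epsilon=1$. Suppose that $\bar R=O_L(x)$ with $p^{-1/2}\le x\le1$. By \eqref{row} and \eqref{holder}, every row fluctuation is $O_L(x)$. By \eqref{col} and \eqref{holder}, so is every column fluctuation.

Now take $F=\bar R_{12}^{L-1}$, $v_{cd}=[\tilde R_{cd}F]$ and $\hat v_{cd}=[\tilde Q_{cd}F]$. We claim that all entries of
\begin{equation}\label{over}
v-\Hc\hat v,\qquad\hat v-\Hr v,\qquad(v_{aa})_a,\qquad H_0v
\end{equation}
are at most $C\mathcal B(x^2)$ in absolute value. For the first two this is Lemma~\ref{lem:cav}. For the third, use $\bar R_{aa}=O_L(p^{-1/2})$. For the fourth, apply \eqref{row} to the fluctuation of the function $g^a$ in Lemma~\ref{lem:lin}(c). That fluctuation involves a single replica, so it has the law it would have at $\theta^0$. Given $\theta^0$ it is an average of independent bounded variables with mean $O(|R_{00}-\rho|)$. It is therefore $O_L(p^{-1/2})$.

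By Lemma~\ref{lem:lin}, the linear map from $(v,\hat v)$ to \eqref{over} is injective, and it does not depend on $p$. Hence $Y^L=v_{12}\le C\mathcal B(x^2)$, and so $\bar R=O_L(x^2+p^{-1/2})$. Starting from Lemma~\ref{lem:loc}, finitely many repetitions give $x=p^{-1/2}$.

For general $m$, a row fluctuation is $\epsilon^{-1}$ times the corresponding one for $m=p$, and so is $O_L(m^{-1/2})$. The bound for column fluctuations then follows from \eqref{col} and \eqref{holder}.
\end{proof}

\begin{lemma}\label{lem:inv}
The operator $I-\Hc\Hr$ is invertible on $V$, for every $A$ and every number of types.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lin}(a) and (b), it suffices to show that $I-\Mc\Mr$ is invertible. Take one type, $m=p$, $\tau=0$ and $F=\bar R_{ab}$, where $(a,b)$ is $(1,2)$ or $(1,1)$. Put $v_{cd}=p[\tilde R_{cd}F]$ and $\hat v_{cd}=p[\tilde Q_{cd}F]$.

By Lemma~\ref{lem:mom}, a term of order at least three has expectation $O(p^{-3/2})$, unless it is a constant multiple of $1/p$. In the proof of Lemma~\ref{lem:cav}, such a term arises only when $F$ is replaced by its omitted summand and no differentiation occurs. This is impossible in \eqref{row}, and in \eqref{col} it contributes $E_*(\psi_{cd}\psi_{ab})/p$. Therefore
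\[
(I-\Hc\Hr)v=(1+1\{a=b\})\,\Hc\mathbf 1_{ab}+O(p^{-1/2}),
\]
where $\mathbf 1_{ab}$ is the symmetric indicator array of the pair $a,b$.

Apply $\mathcal P$, and subtract the value at label $3$ from that at label $1$. This sends $\mathbf 1_{12}$ and $\mathbf 1_{11}$ to the two coordinate vectors. Letting $p\to\infty$ shows that the range of $I-\Mc\Mr$ contains the range of $\Mc$. The identity $z=(I-\Mc\Mr)z+\Mc\Mr z$ then shows that it contains every $z\in\mathbb R^2$.
\end{proof}

\subsection{The Order of Posterior Cumulants}

\begin{lemma}\label{lem:poly}
Let $F$ be a product of fluctuations, and fix $J$ and $K$. There is a polynomial $P(h,\tau)$, with degree and coefficients bounded uniformly in $p$ and $\lambda$, such that
\[
[F]=P(h,\tau)\,[1]+O(m^{-K})\qquad\text{for }|\tau|\le m^{-1/4}.
\]
\end{lemma}

\begin{proof}
Write $F=\Phi F'$. Lemma~\ref{lem:cav}, applied to the arrays $v_{cd}=[\tilde R_{cd}F']$ and $\hat v_{cd}=[\tilde Q_{cd}F']$, expresses $v-\Hc\hat v$ and $\hat v-\Hr v$ through terms of higher order than $F$. By Lemma~\ref{lem:inv}, the same is true of $v$ and $\hat v$. One more application of Lemma~\ref{lem:cav} does the same for $[F]$. By Lemma~\ref{lem:mom} and \eqref{coef}, the errors can be made $O(m^{-K})$.

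Thus any term containing a fluctuation can be replaced by finitely many terms of strictly higher order. Repeat until each term either contains no fluctuation or has order at least $8(J+K)$. Terms of the first kind sum to $P(h,\tau)[1]$. By Lemma~\ref{lem:mom}, \eqref{coef} and the truncation in $h$, a term of order $o$ contributes $O(m^{J-o/8})$. So those of the second kind contribute $O(m^{-K})$.
\end{proof}

\begin{theorem}\label{thm:cum}
Let Assumptions 1--3 hold and let $\alpha$ be regular. For all integers $j\ge2$ and $L\ge1$,
\[
E|\beta_j|^L\le Cm^L,
\]
uniformly in $p$ and $\lambda$. Moreover, $R_{12}-q=O_L(p^{-1/2})$, and the Bayes risk is $M(n)=\rho-q+O(1/p)$.
\end{theorem}

\begin{proof}
We may take $L$ even. The variable $U^a=S^a/m$ is a column fluctuation. Choose a label $a_l$ of each type $l=1,\dots,L$. The tilted posterior mean is the derivative of the cumulant generating function, so
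\[
\nu\Big(\prod_{l=1}^LU^{a_l}\Big)=E\prod_{l=1}^L\Big(\sum_{k\ge0}\frac{\beta_{k+1}}m\,\frac{h_l^k}{k!}\Big).
\]
The coefficient of $\prod_lh_l^{j-1}$ is $E(\beta_j/m)^L/\{(j-1)!\}^L$. It is bounded, by Lemma~\ref{lem:poly} with $\tau=0$ and $J=L(j-1)$.

The bound on the overlap is Lemma~\ref{lem:mom} with $m=p$. For the risk, take $m=p$ and $F=1$ in Lemma~\ref{lem:cav}. Terms of order at least two have expectation $O(1/p)$, so Lemma~\ref{lem:inv} gives $E\bar R_{12}=O(1/p)$.
\end{proof}

\begin{remark}
Moment bounds alone give only $\beta_j=O_L(m^{j/2})$. The cancellations that reduce this to $O_L(m)$ are never computed. They all follow from the boundedness of the coefficients of $P$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:cum} allows discrete priors. With $T$ the centered indicator of $\theta_i\ne0$, it applies to the number of variables in the model.
\end{remark}

\subsection{Validity of the Expansion for the Posterior Density}

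Now let $T(\theta)=\theta-E\theta_1$, and add a condition that takes the place of Cram\'er's.
\begin{enumerate}
\item[4.] On some interval, $\pi$ dominates a positive multiple of Lebesgue measure.
\end{enumerate}
Put $\vartheta=(S-\beta_1)/\beta_2^{1/2}$ and $\kappa_j=\beta_j/\beta_2^{j/2}$. With $\phi$ the standard normal density and $\He_j$ the Hermite polynomials, the formal Edgeworth expansion is
\[
e_k(x)=\phi(x)\sum_{l\ge0}\frac1{l!}\sum_{\substack{j_1,\dots,j_l\ge3\\ \sum(j_i-2)<k}}\frac{\kappa_{j_1}\cdots\kappa_{j_l}}{j_1!\cdots j_l!}\,\He_{j_1+\dots+j_l}(x).
\]
Thus $e_1=\phi$ and $e_3=\phi\,(1+\kappa_3\He_3/6+\kappa_4\He_4/24+\kappa_3^2\He_6/72)$.

The constants in Theorem~\ref{thm:cum} depend on $j$, so that theorem does not by itself bound the error in the characteristic function $\varphi(\tau)=\langle e^{\im\tau S}\rangle$. The next two lemmas treat low and high frequencies.

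\begin{lemma}\label{lem:low}
Fix $J$, and put $\Psi(\tau)=\sum_{j=1}^{J+1}\beta_j(\im\tau)^j/j!$ and $\Gamma=\varphi'-\Psi'\varphi$. Then $E|\Gamma(\tau)|\le Cm^{1-(J+1)/4}$ for $|\tau|\le m^{-1/4}$.
\end{lemma}

\begin{proof}
Let the labels $3$ and $4$ have types $1$ and $2$. In $[(U^1-U^3)(U^2-U^4)]$, retain the powers up to $J$ in each of $h_1$ and $h_2$, and substitute $h_1=\im\tau$ and $h_2=-\im\tau$. The result is $m^{-2}E|\Gamma(\tau)|^2$. Since $[1]=E|\varphi(\tau)|^2$, Lemma~\ref{lem:poly} gives, for any $K$,
\begin{equation}\label{gam}
m^{-2}E|\Gamma(\tau)|^2=P(\tau)E|\varphi(\tau)|^2+O(m^{-K}),
\end{equation}
where $P$ has bounded degree and coefficients.

By the definition of cumulants, $\Gamma$ and its first $J$ derivatives vanish at zero. The supremum of its next derivative over $|\tau|\le m^{-1/2}$ is $O_L(m^{(J+2)/2})$. Also $E|\varphi|^2\ge1/2$ for $|\tau|\le cm^{-1/2}$. On this interval, therefore, $|P(\tau)|\le C(m^J\tau^{2J+2}+m^{-K})$. Restrict to $|\tau|\le cm^{-B}$, where $B\ge1$, and use the equivalence of norms on polynomials of bounded degree. The coefficients of $P$ of degree at most $2J+1$ are $O(m^{J-B}+m^{(2J+1)B-K})$. Choosing first $B$ and then $K$ large makes them $O(m^{-J-1})$. Now \eqref{gam} is $O(m^{-(J+1)/2})$ for all $|\tau|\le m^{-1/4}$.
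\end{proof}

\begin{lemma}\label{lem:high}
The posterior law of $S/m^{1/2}$ is the sum of a measure of mass $\iota$, where $E\iota\le e^{-cm}$, and a measure with a smooth density. The $L^1$ norm $N_j$ of the $j$th derivative of this density is $O_L(1)$. If $\iota\le1/2$, then $\beta_2\ge cm/N_1^2$.
\end{lemma}

\begin{proof}
Write $\pi=\varpi\pi_1+(1-\varpi)\pi_2$, where $\varpi>0$ and $\pi_1$ is a shifted and rescaled version of the density proportional to $\exp\{-1/(1-x^2)\}$ on $(-1,1)$. Every derivative of $\log\pi_1$ has all moments under $\pi_1$. Let $I$ be the latent set of coordinates drawn from $\pi_1$, and let $m_I=\sum_{i\in I}\lambda_i^2$. Let $\iota$ be the posterior probability that $m_I<\varpi m/2$. Hoeffding's inequality bounds $E\iota$.

If $m_I\ge\varpi m/2$, put $b_i=m^{1/2}\lambda_i/m_I$ for $i\in I$, and $b_i=0$ otherwise. Then $\sum b_i^2\le2/\varpi$, and $S/m^{1/2}$ has derivative one in the direction $b$. Given the data, $I$ and the coordinates outside $I$, the remaining coordinates have a smooth compactly supported density $\mathfrak p$. Integration by parts along $b$ gives
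\[
N_j\le\big\langle1\{m_I\ge\varpi m/2\}\,|\partial_b^j\mathfrak p/\mathfrak p|\big\rangle .
\]
The ratio is a polynomial in the variables
\[
\partial_b^l\log\mathfrak p=\sum_{i\in I}b_i^l(\log\pi_1)^{(l)}(\theta_i)+\sum_\mu(x_\mu^\top b)^l\,\partial_u^l\ell(y_\mu\,|\,u_\mu),
\]
whose moments may be computed at the true parameter. For $l=1$, each sum has independent centered summands given $I$, and is $O_L(1)$ by Rosenthal's inequality. For $l\ge2$, Minkowski's inequality suffices. Finally, the density is bounded by $N_1$, which gives the lower bound on the variance.
\end{proof}

\begin{theorem}\label{thm:den}
Let Assumptions 1--4 hold and let $\alpha$ be regular. Apart from a part of mass $\iota$, where $E\iota\le e^{-cm}$, the posterior law of $\vartheta$ has a smooth density $\tilde f$. For every $j\ge3$ and $k\ge1$, uniformly in $p$ and $\lambda$,
\begin{gather}
\kappa_j\,1\{\iota\le1/2\}=O_L(m^{-(j-2)/2}),\label{kappa}\\
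E\min\Big\{1,\ \sup_x|\tilde f(x)-e_k(x)|+\int|\tilde f-e_k|\Big\}\le Cm^{-k/2}.\label{main}
\end{gather}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:cum} and Lemma~\ref{lem:high} give \eqref{kappa}. For \eqref{main} we may suppose that $m$ is large. Take $J=20k$. Outside an event of probability $O(m^{-k})$,
\[
\iota+\int_{|\tau|\le m^{-1/4}}|\Gamma|\le m^{-3k},\qquad N_1+N_{50k}\le m^{0.01},\qquad\max_{2\le j\le J+1}|\beta_j|\le m^{1.01}.
\]
We work where these bounds hold, so that $\beta_2\ge cm^{0.98}$.

For $|\tau|\le m^{-1/4}$, the real part of $\Psi$ decreases in $|\tau|$. Solving $\varphi'=\Psi'\varphi+\Gamma$ gives
\[
|\varphi(\tau)-e^{\Psi(\tau)}|=\Big|\int_0^\tau e^{\Psi(\tau)-\Psi(x)}\Gamma(x)\,dx\Big|\le m^{-3k}.
\]
Thus, for $|t|\le m^{0.05}$, the Fourier transform of $\tilde f$ is within $2m^{-3k}$ of
\[
e^{-t^2/2}\exp\Big\{\sum_{j=3}^{J+1}\kappa_j(\im t)^j/j!\Big\}.
\]
On this range $|\kappa_jt^j|\le Cm^{1.01-0.44j}\le Cm^{-(j-2)/4}$. Expanding the exponential shows that the last display is within $Cm^{-9k/4}e^{-t^2/2}$ of the transform of $e_{9k}$.

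For $|t|>m^{0.05}$, the transform of $\tilde f$ is at most $N_{50k}(\beta_2/m)^{25k}|t|^{-50k}$. Its integral over this range is $O(m^{0.06-2.25k})$, and that of the transform of $e_{9k}$ is smaller than any power of $1/m$. Fourier inversion gives $\sup|\tilde f-e_{9k}|\le Cm^{-2k}$.

Integrate this bound over $|x|\le m^k$. Outside that interval use Chebyshev's inequality for $\tilde f$ and the normal tails of $e_{9k}$. This gives $\int|\tilde f-e_{9k}|\le Cm^{-k}$. By \eqref{kappa}, both norms of $e_{9k}-e_k$ are $O_L(m^{-k/2})$ on $\{\iota\le1/2\}$, and \eqref{main} follows.
\end{proof}

\begin{remark}
The exceptional mass cannot be dispensed with. Under a spike-and-slab prior the posterior law of $S$ has an atom.
\end{remark}

\subsection{Validity of the Expansion for the Posterior Distribution Function}

\begin{theorem}\label{thm:cdf}
Under the assumptions of Theorem~\ref{thm:den}, for every $k\ge1$,
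\[
E\min\Big\{1,\ \sup_B\Big|P(\vartheta\in B\mid\text{data})-\int_Be_k\Big|\Big\}\le Cm^{-k/2},
\]
where the supremum is over Borel sets. In particular, the integrated expansion approximates the posterior distribution function uniformly to this order. The posterior probability of the interval $\beta_1\pm x\beta_2^{1/2}$ differs from $\int_{-x}^x\phi$ by $O(1/m)$ in mean.
\end{theorem}

\begin{proof}
The supremum is at most $\iota+\int|\tilde f-e_k|$. For the interval take $k=2$, and note that $\phi\,\He_3$ is odd.
\end{proof}

\section{Relationship to Existing Expansions}

The series $e_k$ is the formal Edgeworth series studied by \citet{KK}, and for $m$ of order $n$ the bounds \eqref{kappa} and \eqref{main} have their orders. The reason for normality is different. In their setting the posterior concentrates at a mode. Here the average posterior variance of a coordinate tends to $\rho-q>0$, and normality comes from weak dependence among many non-normal coordinates. This is why the rate is governed by $m$. For a single coordinate $m=1$, and no normal limit is asserted; compare \citet{SS}.

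The remainder $p^{L+1}/n^L$ of \citet{KatKat} does not vanish at any order when $p$ is proportional to $n$, and their expansion needs a smooth posterior density. Relative to \citet{LDM}, we need no bound on the signal strength and obtain every order of the expansion. Relative to \citet{BKMMZ}, Theorem~\ref{thm:cum} replaces convergence in probability of $|R_{12}|$ by the rate $p^{-1/2}$ in every moment. Regularity concerns only the global maximizer of \eqref{pot}. Other fixed points may exist, so the theorems also cover regular ratios at which approximate message passing fails to attain the Bayes risk.

These gains come with restrictions. We use an isotropic Gaussian design and a correctly specified prior, and our probabilities average over that prior. Both \citet{LDM} and \citet{SS} allow misspecification. We also make no claim at ratios that are not regular. Finally, $e_k$ is expressed through the exact posterior cumulants. The theorems show that $k+1$ of them determine the posterior of $S$ to order $m^{-k/2}$, but they do not provide an algorithm for computing them.

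\section{Example}

Let $y_\mu=x_\mu^\top\theta+N(0,\sigma^2)$, with the spike-and-slab prior $\pi=(1-\varpi)\delta_0+\varpi N(a,b^2)$, where $0<\varpi<1$ and $b,\sigma>0$. Assumptions 1--4 hold, and $\si(q)=1/(\sigma^2+\rho-q)$. Let $V_r$ be the posterior variance in the first scalar model. Formula \eqref{dscalar} gives $\sq'(r)=EV_r^2$, so
\[
r=\frac{\alpha}{\sigma^2+EV_r},\qquad\Lambda=\frac{r^2}\alpha\,EV_r^2 .
\]
For sparse priors and small noise, the first equation can have several solutions \citep{RP}. Theorems~\ref{thm:cum}--\ref{thm:cdf} apply whenever \eqref{pot} selects a single one and $\Lambda\ne1$ there.

Consider a contrast, so that $\sum\lambda_i=0$. Let $K_{ijl}$ be the expected joint posterior cumulant of $\theta_i,\theta_j,\theta_l$, that is,
\[
K_{ijl}=E\{(\theta_i^1-\theta_i^2)(\theta_j^1-\theta_j^3)(\theta_l^1-\theta_l^4)\}.
\]
Exchangeability of the coordinates gives
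\[
E\beta_3=(K_{111}-3K_{112}+2K_{123})\sum_i\lambda_i^3 .
\]
Up to $O(1/p)$, each $K$ is the expectation of a product of coordinate averages. By Lemma~\ref{lem:mom}, $K_{112}$ and $K_{123}$ tend to zero, and $K_{111}$ tends to the expected third posterior cumulant $c_3(r)$ of the scalar model. This limit is continuous in $r$, and $c_3(0)$ is the third cumulant of $\pi$. Since $r\le\alpha/\sigma^2$, it is nonzero if $\pi$ is skewed and $\alpha$ is small.

Now compare two groups of coefficients. Take $\lambda_i=1$ on the first group, $\lambda_i=-1/2$ on a second group twice as large, and $\lambda_i=0$ elsewhere. Then $\sum\lambda_i^3=m/2$. If $\alpha$ is regular and $c_3(r)\ne0$, we have $|E\beta_3|\ge cm$ for large $p$. By Theorem~\ref{thm:cum} and the Paley--Zygmund inequality, $|\kappa_3|\ge cm^{-1/2}$ with probability bounded away from zero. Theorem~\ref{thm:cdf}, with $k=1$ and $k=2$, shows that the normal approximation has expected total variation error of exact order $m^{-1/2}$ as $m\to\infty$. The first Edgeworth correction reduces the error to $O_P(1/m)$.

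\end{document}
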